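\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\skal}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\title[Polynomials in log-concave random vectors]{Decoupling and multi-level concentration for polynomials in log-concave random vectors}
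\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an arbitrary log-concave random vector and $f$ a polynomial of degree $D$. We prove that all moments and tails of $f(X)-\E f(X)$ are dominated by those of the decoupled chaoses whose coefficients are the expected derivatives of $f$. The constants depend on $D$ only: there is no loss in the dimension or in the order of the moment, and no independence or symmetry is assumed. The estimate is two-sided for sums of $D$ independent copies of a log-concave vector, so it is the best bound that can be given in terms of one-dimensional marginals.

As a consequence, any comparison between the moments of linear forms extends to polynomials of every degree. In particular, multi-level concentration inequalities known for independent sub-exponential variables carry over to log-concave vectors with comparable marginals. The proof uses the diffusion associated with the moment map.
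\end{abstract}
\maketitle

\section{Introduction}

Let $X=(X_1,\dots,X_n)$ be a random vector and $f\colon\R^n\to\R$ a polynomial. If the coordinates of $X$ are independent, the fluctuations of $f(X)$ are well understood. Adamczak and Wolff \cite{AW15} treated sub-Gaussian coordinates, and G\"otze, Sambale and Sinulis \cite{GSS19} treated $\alpha$-sub-exponential ones. Both papers obtain \emph{multi-level} tail bounds, with one regime for each of several norms of the tensors $\E f^{(d)}(X)$, where $f^{(d)}$ is the tensor of $d$-th order partial derivatives. Both proofs begin by \emph{decoupling}: the factors of each monomial are replaced by independent copies, after which the polynomial can be estimated one linear form at a time.

Decoupling is where independence enters, and some such hypothesis is needed. If $G$ is a standard Gaussian vector and $\xi$ is independent of it and uniform on $\{1,2\}$, then $X=\xi G$ has sub-Gaussian marginals, yet $|X|^2$ fluctuates on the scale $n$ rather than $\sqrt n$. In this paper we show that log-concavity can take the place of independence. Recall that a random vector is \emph{log-concave} if, on its affine hull, it has a density $e^{-V}$ with $V$ convex. Uniform distributions on convex bodies are the main examples. All linear forms in such a vector are sub-exponential.

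We write $\norm{\cdot}_p$ for the $L^p$ norm, $|\cdot|$ for the Euclidean norm and $\norm{\cdot}_{\HS}$ for the Hilbert--Schmidt norm. The letter $C$ stands for an absolute constant and $C_D$ for a constant depending only on $D$; their values may change from line to line. We begin with a simple consequence of our results, which has the form of \cite[Theorem 1.2]{GSS19}.

\begin{proposition}\label{prop:HS}
Let $X$ be centered and log-concave, let $\alpha\in[1,2]$, and assume that $\norm{\skal{\theta,X}}_p\le Mp^{1/\alpha}|\theta|$ for all $\theta\in\R^n$ and $p\ge2$. If $f$ is a polynomial of degree $D$, then for all $t>0$
\[
\PP(|f(X)-\E f(X)|\ge t)\le 2\exp\Big(-\frac1{C_D}\min_{1\le d\le D}\Big(\frac{t}{M^d\norm{\E f^{(d)}(X)}_{\HS}}\Big)^{\alpha/d}\Big).
\]
\end{proposition}

This bound sees the marginals only through $M$ and $\alpha$, and the derivatives only through their Hilbert--Schmidt norms. The main theorem loses neither kind of information.

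\subsection{Main results}
Let $X^{(1)},X^{(2)},\dots$ be independent copies of $X$. To a polynomial $f$ we associate the decoupled chaoses
\[
S_d(f):=\big\langle\E f^{(d)}(X),\,X^{(1)}\otimes\dots\otimes X^{(d)}\big\rangle
=\sum_{i_1,\dots,i_d}\E\big[\partial_{i_1}\cdots\partial_{i_d}f(X)\big]X^{(1)}_{i_1}\cdots X^{(d)}_{i_d}.
\]

\begin{theorem}\label{thm:main}
Let $X$ be a centered log-concave random vector in $\R^n$ and $f$ a polynomial of degree at most $D$. Then for every $p\ge1$
\begin{equation}\label{eq:main}
\norm{f(X)-\E f(X)}_p\le C_D\sum_{d=1}^D\norm{S_d(f)}_p,
\end{equation}
and for every $t>0$
\begin{equation}\label{eq:tail}
\PP\big(|f(X)-\E f(X)|>C_Dt\big)\le C_D\,\PP\Big(\max_{1\le d\le D}|S_d(f)|\ge t\Big).
\end{equation}
\end{theorem}

The tensors are not assumed to vanish on diagonals, and centering is only a normalization. Inequality \eqref{eq:main} cannot be reversed for every $X$. For the isotropic uniform distribution on a Euclidean ball and $f(x)=|x|^2$, the left-hand side is at most $2$ when $p=2$, while $\norm{S_2(f)}_2=2\sqrt n$. However, such cancellations disappear after a bounded number of convolutions.

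\begin{theorem}\label{thm:two}
Let $X$ be the sum of $D$ independent copies of a centered log-concave random vector. Then for every polynomial $f$ of degree at most $D$ and every $p\ge1$
\[
\frac1{C_D}\sum_{d=1}^D\norm{S_d(f)}_p\le\norm{f(X)-\E f(X)}_p\le C_D\sum_{d=1}^D\norm{S_d(f)}_p .
\]
\end{theorem}

Passing to such a sum preserves log-concavity and changes the moments of linear forms by a factor of at most $D$. Hence \eqref{eq:main} is optimal for every prescribed behavior of the one-dimensional marginals.

The right-hand side of \eqref{eq:main} is linear in each of the independent vectors $X^{(j)}$. They can therefore be exchanged one at a time, by conditioning on the others. This gives a comparison principle.

\begin{corollary}\label{cor:comp}
Let $X$ be centered and log-concave, and let $p\ge1$. Let $\xi$ be any random vector with $\norm{\skal{\theta,X}}_p\le M\norm{\skal{\theta,\xi}}_p$ for all $\theta\in\R^n$, and let $\xi^{(j)}$ be independent copies of $\xi$. Then for every polynomial $f$ of degree at most $D$
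\[
\norm{f(X)-\E f(X)}_p\le C_D\sum_{d=1}^DM^d\big\lVert\skal{\E f^{(d)}(X),\xi^{(1)}\otimes\dots\otimes\xi^{(d)}}\big\rVert_p .
\]
\end{corollary}

\begin{remark}
Lata\l a and Wojtaszczyk \cite{LW08} conjectured that the concentration of a log-concave measure is governed, at every level $p$, by the $p$-th moments of linear forms. Corollary \ref{cor:comp} establishes this principle for polynomials. We do not prove their conjecture, which concerns arbitrary sets, and we have not optimized the dependence on $D$.
\end{remark}

\subsection{Related work}
Decoupling for independent variables is due to McConnell--Taqqu, Kwapie\'n and de la Pe\~na--Montgomery-Smith; see \cite{PG99}. Two-sided estimates for decoupled chaoses were proved by Lata\l a \cite{La06} for Gaussian variables and by Kolesko and Lata\l a \cite{KL15} for log-convex tails. For log-concave tails they were proved by Adamczak and Lata\l a \cite{AL12} up to order three, and recently in every order by Meller \cite{Me26}. The form of \eqref{eq:main}, with expected derivatives as coefficients, and the induction by conditioning on one independent copy come from \cite{AW15}.

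For dependent coordinates, the usual route starts from a functional inequality. Logarithmic Sobolev inequalities are used in \cite{AW15}, modified ones in \cite{ABW17}, and Poincar\'e inequalities in \cite{GS19}. The resulting bounds involve chaoses in Gaussian or Weibull variables, rather than in copies of $X$.

For log-concave vectors, the case $p=2$, $f(x)=|x|^2$ of \eqref{eq:main} is the thin-shell theorem of Klartag and Lehec \cite{KL25}. Chen and Klartag \cite{CK26} reproved it with the moment map, and Letwin \cite{Le26} and Bizeul extended their argument to all quadratic forms. The Kannan--Lov\'asz--Simonovits (KLS) conjecture was then proved in \cite{BKL26,SZ26,BK26}, and a proof by the moment map is presented by E.~Milman in \cite{Mi26}. Iterating the KLS inequality gives \eqref{eq:main} for $p=2$, as well as Proposition \ref{prop:HS} for $\alpha=1$. For sub-Gaussian log-concave vectors, a logarithmic Sobolev inequality is obtained in \cite{OA26}. Together with \cite{AW15}, it gives Proposition \ref{prop:HS} for $\alpha=2$ and Corollary \ref{cor:explicit}\,(1) below. The comparison of weak and strong moments of norms is due to Zhang \cite{Zh26}.

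Those Poincar\'e and logarithmic Sobolev inequalities measure gradients in the Euclidean norm. Theorem \ref{thm:main} instead involves the norm $\theta\mapsto\norm{\skal{\theta,X}}_p$, which for large $p$ can be far from Euclidean. Our proof uses none of the results in the preceding paragraph. It rests on the Riemannian structure of the moment map, developed by Kolesnikov \cite{Ko14} and Klartag \cite{Kl14}. The use of second differences in the Monge--Amp\`ere equation goes back to Caffarelli \cite{Ca00}, and the infinitesimal form of Lemma \ref{lem:Phi} is the inequality used in \cite{CK26,Le26,Mi26}. The variation of geodesics in Section \ref{sec:Psi} is in the spirit of Kendall's coupling \cite{Ke86}. The choice of a curve of parameters in Section \ref{sec:linear} is modeled on Gross's proof of hypercontractivity \cite{Gr75}.

\subsection{Outline}
Section \ref{sec:appl} contains applications. Section \ref{sec:moment} recalls a diffusion which preserves the law of $X$ and has the linear functions as eigenfunctions. Running $D$ conditionally independent copies of it from $X$, we can write $f(X)$ as a conditional expectation of a multi-affine function. The difficulty is that the size of each increment depends on the starting point, and hence on the other factors. In Section \ref{sec:Psi} we bound the Laplace transform of an increment by a function $\Psi$ which satisfies a dimension-free differential inequality. In Section \ref{sec:linear} we use this inequality to replace one increment by an independent copy of $X$. The main results follow by induction in Section \ref{sec:poly}. Two matrix estimates are proved in Appendix \ref{sec:app}.

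\section{Applications}\label{sec:appl}

Moment bounds are turned into tail bounds by Markov's inequality, in the form $\PP(|Z|>e\norm Z_p)\le e^{-p}$.

\begin{proof}[Proof of Proposition \ref{prop:HS}]
For a matrix $B$ and $p\ge2$, Minkowski's inequality in $L^{p/2}$ gives $\norm{\,|BX|\,}_p\le Mp^{1/\alpha}\norm B_{\HS}$. Applying this $d$ times yields $\norm{S_d(f)}_p\le(Mp^{1/\alpha})^d\norm{\E f^{(d)}(X)}_{\HS}$. Now use \eqref{eq:main} and optimize in $p$.
\end{proof}

\subsection{Explicit multi-level bounds}
Let $A=(a_{\mathbf i})$ be a $d$-tensor and $\mathcal J$ a partition of $[d]=\{1,\dots,d\}$. Then $\norm A_{\mathcal J}$ denotes the supremum of $\sum_{\mathbf i}a_{\mathbf i}\prod_{J\in\mathcal J}x^J_{\mathbf i_J}$ over arrays $x^J$ of Euclidean norm at most one. For $I\subset[d]$, let $A_{\mathbf i_{I^c}}$ be the tensor obtained by fixing the indices $\mathbf i_I$. We write $P(I^c)$ for the set of partitions of $I^c$. For $I=[d]$ the only partition is the empty one, and the norm is the absolute value.

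\begin{corollary}\label{cor:explicit}
Let $X$ be centered and log-concave, $f$ a polynomial of degree at most $D$, and $A^d:=\E f^{(d)}(X)$.
\begin{enumerate}
\item If $\norm{\skal{\theta,X}}_p\le M\sqrt p\,|\theta|$ for some $p\ge2$ and all $\theta$, then
\[
\norm{f(X)-\E f(X)}_p\le C_D\sum_{d=1}^DM^d\sum_{\mathcal J\in P([d])}p^{|\mathcal J|/2}\norm{A^d}_{\mathcal J}.
\]
\item If $\norm{\skal{\theta,X}}_p\le M(\sqrt p\,|\theta|+p\max_i|\theta_i|)$ for some $p\ge2$ and all $\theta$, then
\[
\norm{f(X)-\E f(X)}_p\le C_D\sum_{d=1}^DM^d\sum_{I\subset[d]}\sum_{\mathcal J\in P(I^c)}p^{|I|+|\mathcal J|/2}\max_{\mathbf i_I}\norm{A^d_{\mathbf i_{I^c}}}_{\mathcal J}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Corollary \ref{cor:comp} to a vector $\xi$ with independent standard Gaussian, respectively symmetric exponential, coordinates. In both cases the moments of the decoupled chaoses in $\xi$, including the linear ones, are of the order of the displayed sums. This is \cite[Theorem 1]{La06}, respectively \cite[Example 3]{KL15}.
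\end{proof}

Part (2) is the estimate of \cite[Theorem 6.2]{GSS19} for $\alpha=1$, with independence replaced by log-concavity. By \cite{BN03}, its hypothesis holds for all $p$, with $M=C\max_i\norm{X_i}_2$, whenever $X$ is unconditional. More generally, one may take for $\xi$ any vector of independent symmetric variables with log-concave tails, for instance Weibull variables with shape parameter $\alpha\ge1$. The right-hand side of Corollary \ref{cor:comp} is then evaluated by \cite[Theorem 1.1]{Me26}.

\subsection{Quadratic forms}
Let $A$ be a symmetric matrix and $X'$ an independent copy of $X$. For $f(x)=\skal{x,Ax}$ we have $S_1(f)=0$, so that
\[
\norm{\skal{X,AX}-\E\skal{X,AX}}_p\le C\norm{\skal{X,AX'}}_p
\]
for every centered log-concave $X$. The choice $A=B^TB$ controls the Euclidean norm of a linear image $BX$. Taking for $A$ an orthogonal projection controls the distance to a subspace. Under the hypothesis of Corollary \ref{cor:explicit}\,(2), the bound becomes
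\[
CM^2\Big(\sqrt p\,\norm A_{\HS}+p\norm A_{\mathrm{op}}+p^{3/2}\max_i|(a_{ij})_j|+p^2\max_{i,j}|a_{ij}|\Big),
\]
which has the four regimes of the Hanson--Wright-type inequality in \cite[Proposition 1.5]{GSS19}.

\subsection{Vector-valued polynomials}
Inequality \eqref{eq:main} remains true for polynomials with values in a Euclidean space. To see this, apply it to $\skal{f,G}$ for a standard Gaussian vector $G$, and take the $L^p$ norm in $G$. For example, let $\mathbf X$ be a centered random matrix whose entries are jointly log-concave, and $\mathbf X'$ an independent copy. Then
\[
\big\lVert\,\norm{\mathbf X\mathbf X^T-\E\mathbf X\mathbf X^T}_{\HS}\big\rVert_p\le C\big\lVert\,\norm{\mathbf X(\mathbf X')^T}_{\HS}\big\rVert_p ,
\]
with no independence required of the rows or columns.

\section{The moment map and its diffusion}\label{sec:moment}

We call $X$ \emph{regular} if it is centered and has a density $e^{-V}$, where $V$ is smooth and $\varepsilon I\le\nabla^2V\le\varepsilon^{-1}I$ for some $\varepsilon>0$. It suffices to prove \eqref{eq:main} for regular vectors. Indeed, add to $X$ an independent Gaussian vector with covariance $\delta I$, multiply the density by $e^{-\delta|x|^2}$, normalize and recenter. The result is regular, and as $\delta\to0$ it converges to $X$ in distribution and with all moments. Both sides of \eqref{eq:main} pass to the limit.

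From now on, until the end of the proof of \eqref{eq:main}, $X$ is regular. Constants denoted by $C_*$ may depend on $\varepsilon$, $n$ and other data. They serve only to justify limits and differentiations.

By \cite{CK15} there is a convex function $\varphi$ such that $\nu(dy)=e^{-\varphi(y)}dy$ is a probability measure and
\[
x(y):=\nabla\varphi(y)
\]
has the law of $X$ under $\nu$. For regular $X$, the function $\varphi$ is smooth on $\R^n$ and its Hessian $H:=\nabla^2\varphi$ satisfies $\varepsilon I\le H\le\varepsilon^{-1}I$; see \cite[Proposition 4.4]{FM22} and \cite[Section 2]{Mi26}. The change of variables formula reads
\begin{equation}\label{eq:MA}
\log\det H(y)=V(x(y))-\varphi(y).
\end{equation}

Let $\M$ be $\R^n$ with the Riemannian metric $H$, and let $\rho$ be its distance. The manifold $\M$ is complete. Write $\nu=e^{-h}\,\mathrm{vol}$. The weighted Laplacian is
\[
Lu=\Delta_{\M}u-\skal{\nabla h,\nabla u}_{\M}=\tr(H^{-1}\nabla^2u)-\skal{\nabla V(x),\nabla u},
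\]
where the last expression uses Euclidean derivatives in $y$. Differentiating \eqref{eq:MA} gives $Lx=-x$.

A \emph{frame} at $y$ is a matrix $F$ with $F^TH(y)F=I$. The Christoffel symbols of $\M$ are $\frac12H^{-1}\nabla^3\varphi$. Hence a parallel frame along a curve $\gamma$ satisfies $\dot F=-\frac12H^{-1}\dot HF$, that is,
\begin{equation}\label{eq:frame}
\frac d{ds}(HF)=HF\,A,\qquad\text{where } A:=\tfrac12F^T\dot HF\text{ is symmetric}.
\end{equation}
Kolesnikov \cite[Corollary 4.2]{Ko14} computed the Bakry--\'Emery tensor $\Ric_\nu=\Ric_{\M}+\nabla^2_{\M}h$ and found
\[
\Ric_\nu(\dot\gamma,\dot\gamma)=\tfrac12\skal{H\dot\gamma,\dot\gamma}+\tfrac14\tr(H^{-1}\dot HH^{-1}\dot H)+\tfrac12\skal{\nabla^2V(x)H\dot\gamma,H\dot\gamma}.
\]
Since $V$ is convex, this implies
\begin{equation}\label{eq:Ric}
\Ric_\nu(\dot\gamma,\dot\gamma)\ge\tfrac12|\dot\gamma|_{\M}^2+\norm A_{\HS}^2 .
\end{equation}

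Let $(Y_t)$ be the diffusion with generator $L$, let $P_t$ be its semigroup, and write $\E_y$ for the expectation when $Y_0=y$. The process $x(Y_t)$ has linear drift and a bounded diffusion matrix. It therefore has all moments, and $e^tx(Y_t)$ is a martingale.

We use the following standard consequences of completeness and $\Ric_\nu\ge\frac12$; see \cite[Chapters 5 and 9]{BGL14} and \cite[Chapter 2]{Wa14}. They hold on the products $\M^m$ as well.

\begin{lemma}\label{lem:BE}
Let $t>0$, and let $u$ be locally Lipschitz, with $u$ and $du$ of polynomial growth.
\begin{enumerate}
\item We have $d(P_tu)_y=\E_y[du_{Y_t}\circ W_t]$. Here the damped parallel transport $W_t\colon T_y\M\to T_{Y_t}\M$ is continuous in $t$, does not depend on $u$, and has norm at most $e^{-t/2}$.
\item (Harnack inequalities.) For $y,y'\in\M$ and $p>1$,
\[
|P_tu(y')|^p\le P_t|u|^p(y)\,e^{\frac p{p-1}\frac{\rho(y,y')^2}{4t}},\qquad P_tu(y')\le\log P_te^u(y)+\frac{\rho(y,y')^2}{4t}.
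\]
\item (Dual form of Talagrand's inequality.) For Lipschitz $u$ and $y\in\M$,
\[
\log\E_ye^{u(Y_t)}\le\E_y\sup_{y'}\big\{u(y')-\tfrac14\rho(Y_t,y')^2\big\}.
\]
\item For every Borel set $E$ we have $\int e^{\rho(y,E)^2/8}\,d\nu(y)\le1/\nu(E)$.
\end{enumerate}
\end{lemma}

We also need Borell's inequality \cite[Theorem 2.4.6]{BGVV14}, valid for any log-concave $X$:
\begin{equation}\label{eq:Borell}
\norm{\skal{\theta,X}}_q\le C\frac qp\norm{\skal{\theta,X}}_p,\qquad q\ge p\ge1.
\end{equation}
Finally, the following estimate is elementary. If $Z\ge0$ and $\E e^Z\le2e^s$ with $s\ge0$, then $\E(Z-s)_+^q\le2\Gamma(q+1)\le q^q$ for $q\ge3$, and so
\begin{equation}\label{eq:expmom}
\norm Z_q\le s+q .
\end{equation}

\section{A local substitute for the Laplace transform}\label{sec:Psi}

Let $u(y,\zeta)$ be a function of $y\in\M$ and of a parameter $\zeta$ in an open subset of $\R^N$. For a linear map $\Xi\colon T_y\M\to\R^N$ put
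\[
\B(u,\Xi):=\tr(\Xi^*\,d_y\nabla_\zeta u),\qquad\Q(u,\Xi):=\tr(\Xi^*\,\nabla^2_\zeta u\;\Xi).
\]
Adjoints are taken with respect to the metric of $\M$. The definition of $\Q$ makes sense for a linear map on any Euclidean space. We say that $u$ \emph{satisfies} $\N(k,a)$ if
\begin{equation}\label{eq:N}
\G_\Xi u:=Lu+2\B(u,\Xi)+a\Q(u,\Xi)\ge-ku\qquad\text{for all }\Xi,
\end{equation}
where $L$ acts on $y$. For non-smooth $u$, this is meant in the sense of distributions for each constant matrix $\Xi$. If $(e_i)$ is an orthonormal basis of $T_y\M$, then in normal coordinates at $y$
\begin{equation}\label{eq:sos}
\G_\Xi=\sum_i(\partial_{e_i}+\partial_{\Xi e_i})^2+(a-1)\sum_i\partial_{\Xi e_i}^2-\skal{\nabla h,\nabla\,\cdot\,}_{\M}.
\end{equation}
In particular, $\G_\Xi$ is degenerate elliptic when $a\ge1$.

For $\theta\in\R^n$ define
\begin{align*}
\Phi(y,\theta)&:=\varphi(y+\theta)+\varphi(y-\theta)-2\varphi(y),\\
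\Psi(y,\theta)&:=\sup_{y_+,y_-\in\M}\Big\{\skal{\theta,x(y_+)-x(y_-)}+10\,\Phi(y_-,\theta)-\tfrac14\rho(y,y_+)^2-\tfrac14\rho(y,y_-)^2\Big\}.
\end{align*}
Both functions are convex in $\theta$ and lie between $0$ and $C_*|\theta|^2$. The supremum is attained, at points within distance $C_*|\theta|$ of $y$. Hence $\Psi(\cdot,\theta)$ is $C_*|\theta|$-Lipschitz. Since $\rho(\cdot,y')^2$ is locally semiconcave, uniformly for $y'$ in compact sets, $\Psi$ is locally semiconvex in $(y,\theta)$.

The first term in the definition of $\Psi$ controls the increments of the diffusion. The term $10\,\Phi$ supplies the convexity in $\theta$ that is needed for \eqref{eq:N}.

\begin{lemma}\label{lem:Phi}
Let $F$ be a frame at $y$. Put $K_\pm:=F^TH(y\pm\theta)F$ and $R:=\sum_\pm\tr(K_\pm-I-\log K_\pm)\ge0$. Then $L\Phi\ge-\Phi+R$ at $(y,\theta)$.
\end{lemma}

\begin{proof}
Write $x=x(y)$ and $x_\pm=x(y\pm\theta)$. By the convexity of $V$ and \eqref{eq:MA},
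\[
\skal{\nabla V(x),x_\pm-x}\le V(x_\pm)-V(x)=\log\det K_\pm+\varphi(y\pm\theta)-\varphi(y).
\]
Insert this into $L\Phi=\sum_\pm\big[\tr(K_\pm-I)-\skal{\nabla V(x),x_\pm-x}\big]$.
\end{proof}

\begin{lemma}\label{lem:local}
For all $y$, $\theta$ and $T>0$,
\[
\E_y\exp\big|\skal{\theta,x(Y_T)-e^{-T}x(y)}\big|\le2\exp\big(P_T\Psi(y,\theta)\big).
\]
\end{lemma}

\begin{proof}
Let $u=\pm\skal{\theta,x(\cdot)}$. Choosing one of the points $y_\pm$ equal to the base point $z$ shows that $\sup_{y'}\{u(y')-\frac14\rho(z,y')^2\}\le u(z)+\Psi(z,\theta)$. Now apply Lemma \ref{lem:BE}\,(3), together with $P_Tu=e^{-T}u$.
\end{proof}

On average, $\Psi$ is controlled by the moments of linear forms.

\begin{lemma}\label{lem:size}
There is an absolute constant $c_0>0$ such that, whenever $p\ge3$ and $\norm{\skal{\theta,X}}_p\le2c_0p$, we have $\norm{\Psi(\cdot,\theta)}_{L^{2p}(\nu)}\le6p$.
\end{lemma}

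\begin{proof}
Put $u=\skal{\theta,x(\cdot)}$ and $J:=\int e^{110|u|}d\nu$. Expanding the exponential and using \eqref{eq:Borell} for moments of order greater than $p$, we get
\[
J\le e^{220c_0p}+\sum_{j\ge1}(Cc_0)^j\le2e^p
\]
if $c_0$ is small enough.

By convexity, $\Phi(y,\theta)\le u(y+\theta)-u(y-\theta)$ and $\varphi(z\mp\theta)\ge\varphi(z)\mp u(z)$. Substituting $z=y\pm\theta$ gives $\int e^{\pm\lambda u(y\pm\theta)}d\nu(y)\le\int e^{\pm(\lambda+1)u}d\nu$. By the Cauchy--Schwarz inequality, it follows that
\begin{equation}\label{eq:Phiexp}
\int e^{\lambda\Phi}\,d\nu\le\int e^{(2\lambda+1)|u|}\,d\nu,\qquad\lambda\ge0.
\end{equation}

We have $u=eP_1u$. Also $\Phi\le eP_1\Phi$, because $\Phi(\cdot,\theta)$ is bounded and $L\Phi\ge-\Phi$. The second inequality in Lemma \ref{lem:BE}\,(2), with $t=1$, therefore gives
\[
\Psi(y,\theta)\le\log P_1e^{eu}(y)+\log P_1e^{e(10\Phi-u)}(y).
\]
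Using the Cauchy--Schwarz inequality twice, the invariance of $\nu$, and \eqref{eq:Phiexp} with $\lambda=20e$, we obtain $\int e^{\Psi/2}d\nu\le J\le2e^p$. The claim follows from \eqref{eq:expmom}.
\end{proof}

The next proposition is the core of the argument.

\begin{proposition}\label{prop:Psi}
The function $\Psi$ satisfies $\N(1,500)$.
\end{proposition}

\begin{proof}
Fix $(y,\theta)$. We construct a smooth function $\psi\le\Psi$ near $(y,\theta)$, equal to $\Psi$ at this point, such that $\G_\Xi\psi\ge-\Psi$ at $(y,\theta)$ for all $\Xi$. This suffices. By Alexandrov's theorem, $\Psi$ is twice differentiable almost everywhere, and at such points $\G_\Xi\Psi\ge\G_\Xi\psi$. The singular part of the Hessian of $\Psi$ is positive semidefinite, so it contributes a nonnegative measure to $\G_\Xi\Psi$.

\textbf{Step 1.} We first choose a subspace of directions. Let $y_\pm$ attain the supremum, and let $\gamma_\pm\colon[0,1]\to\M$ be minimizing geodesics from $y$ to $y_\pm$. Transport a frame $F$ at $y$ parallelly along them, obtaining frames $F_\pm(s)$, and write $F_\pm=F_\pm(1)$. With $A_\pm$ as in \eqref{eq:frame}, put
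\[
\ell^2:=\sum_\pm\int_0^1\norm{A_\pm}_{\HS}^2\,ds,\qquad\Gamma:=F_-^TH(y_+)F_+=(H(y_-)F_-)^{-1}H(y_+)F_+ .
\]
Follow the curve from $y_-$ through $y$ to $y_+$. By \eqref{eq:frame}, $\Gamma$ is the final value of a solution of $\dot\Gamma=\Gamma A$, $\Gamma_0=I$, where $A$ is symmetric and $\int\norm A_{\HS}\le\sqrt2\,\ell$. Lemma \ref{lem:trim} provides a subspace $E_1\subset\R^n$ of codimension at most $\ell^2/8$ on which $\Gamma-I$ has squared Hilbert--Schmidt norm at most $450\,\ell^2$.

Let $K_\pm$ and $R$ be as in Lemma \ref{lem:Phi}, for the point $y_-$ and the frame $F_-$, and let $K=K_++K_-$. Let $E_2$ be the span of the eigenvectors of $K$ with eigenvalue at least $1$. By Lemma \ref{lem:matrix}, its codimension is at most $3R$. Let $\Pi$ be the orthogonal projection onto $\{v\in E_1:(\Gamma-I)v\in E_2\}$, and let $k$ be the rank of $I-\Pi$. Then
\begin{equation}\label{eq:Pi}
k\le\tfrac18\ell^2+3R,\qquad\norm{K^{-1/2}(\Gamma-I)\Pi}_{\HS}^2\le450\,\ell^2 .
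\end{equation}

\textbf{Step 2.} We now define $\psi$. In the directions of $\Pi$, the endpoints will follow the base point by parallel transport. In the other $k$ directions they will be detached from it. For $z=(z',z'')\in\R^n\times\R^n$ put
\[
O_sz:=\Pi z'+(I-\Pi)\big(\cos(\tfrac{\pi s}2)z'+\sin(\tfrac{\pi s}2)z''\big),\qquad\gamma_\pm^z(s):=\exp_{\gamma_\pm(s)}\big(F_\pm(s)O_sz\big).
\]
Then $O_0z=z'$, $O_sO_s^T=I$ and $\norm{\dot O_s}_{\HS}^2=\pi^2k/4$. Let $b_+(\cdot,\theta')=\skal{\theta',x(\cdot)}$ and $b_-=10\,\Phi-b_+$, and set
\[
\beta(z,\theta'):=\sum_\pm\Big[b_\pm(\gamma_\pm^z(1),\theta')-\frac14\int_0^1|\dot\gamma_\pm^z|_{\M}^2\,ds\Big].
\]
Both curves $\gamma^z_\pm$ start at $\exp_y(Fz')$, and the energy of a curve is at least the squared distance between its endpoints. Hence $\beta(z,\theta')\le\Psi(\exp_y(Fz'),\theta')$, with equality at $(0,\theta)$. Define
\[
\psi(\exp_y(Fz'),\theta'):=\beta((z',0),\theta').
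\]

\textbf{Step 3.} We estimate $L\psi$. All derivatives are evaluated at $z=0$, $\theta'=\theta$. The function $z''\mapsto\beta((0,z''),\theta)$ is maximal at $0$, so that $\Delta_{\M}\psi=\Delta_{z'}\beta\ge\Delta_z\beta$. The curves $r\mapsto\gamma_\pm^{rz}(s)$ are geodesics, so the second variation formula for the energy has no boundary terms. Since $O_sO_s^T=I$, it gives
\[
\Delta_z\beta=\sum_\pm\Big[\Delta_{\M}b_\pm(y_\pm)+\frac12\int_0^1\Ric_{\M}(\dot\gamma_\pm,\dot\gamma_\pm)\,ds\Big]-\frac{\pi^2}4k .
\]
By the first variation formula and the maximality of $y_\pm$, the Riemannian gradients are $\nabla b_\pm(y_\pm)=\frac12\dot\gamma_\pm(1)$ and $\nabla\psi(y)=\frac12\sum_\pm\dot\gamma_\pm(0)$. Moreover,
\[
\skal{\nabla h,\dot\gamma_\pm(1)}_{\M}-\skal{\nabla h,\dot\gamma_\pm(0)}_{\M}=\int_0^1\nabla_{\M}^2h(\dot\gamma_\pm,\dot\gamma_\pm)\,ds .
\]
Therefore
\[
L\psi\ge\sum_\pm\Big[Lb_\pm(y_\pm)+\frac12\int_0^1\Ric_\nu(\dot\gamma_\pm,\dot\gamma_\pm)\,ds\Big]-\frac{\pi^2}4k .
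\]
We have $Lb_+=-b_+$, and $Lb_-(y_-)\ge-b_-(y_-)+10R$ by Lemma \ref{lem:Phi}. By \eqref{eq:Ric}, the curvature terms add up to at least $\frac14\sum_\pm\rho(y,y_\pm)^2+\frac12\ell^2$. Using $\pi^2/4<5/2$ and \eqref{eq:Pi}, we conclude that
\begin{equation}\label{eq:Lpsi}
L\psi\ge-\Psi+10R+\tfrac12\ell^2-\tfrac52k\ge-\Psi+\tfrac52R+\tfrac3{16}\ell^2 .
\end{equation}

\textbf{Step 4.} It remains to treat the terms containing $\Xi$. Define the matrix $\xi$ by $\Xi F=F_-\xi$. The derivative of $\gamma_\pm^z(1)$ in $z'$ is $F_\pm\Pi$. Furthermore $\nabla_\theta\Phi(y,\theta)=x(y+\theta)-x(y-\theta)$. Hence
\[
\B(\psi,\Xi)=\tr(\xi^TZ),\qquad\Q(\psi,\Xi)=10\norm{K^{1/2}\xi}_{\HS}^2,
\]
where $Z:=\big(\Gamma-I+10(K_+-K_-)\big)\Pi$. Completing the square, and using \eqref{eq:Pi} and Lemma \ref{lem:matrix}, we get
\[
2\B(\psi,\Xi)+500\,\Q(\psi,\Xi)\ge-\frac{\norm{K^{-1/2}Z}_{\HS}^2}{5000}\ge-\frac{900\,\ell^2+400R}{5000}.
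\]
Since $\frac9{50}<\frac3{16}$ and $\frac2{25}<\frac52$, adding \eqref{eq:Lpsi} gives $\G_\Xi\psi\ge-\Psi$.
\end{proof}

\section{The linear case: decoupling one factor}\label{sec:linear}

Let $Y_0$ have law $\nu$, and realize $X$ as $x(Y_0)$. Given $Y_0$, let $(Y^j_t)_{t\ge0}$, $j=0,1,2,\dots$, be independent diffusions with generator $L$, all started at $Y_0$. Let $\mathcal F_t$ be generated by these paths up to time $t$, and let $X'$ be a copy of $X$ independent of all of them.

\begin{proposition}\label{prop:key}
Let $p\ge3$, $m\ge1$ and $T>0$. Let $\Theta\colon\M^m\to\R^n$ be locally Lipschitz, with $\Theta$ and $d\Theta$ of polynomial growth, and put $\Theta_t:=\E[\Theta(Y^1_{T+1},\dots,Y^m_{T+1})\mid\mathcal F_t]$. Then
\[
\big\lVert\skal{\Theta_T,\,x(Y_T^0)-e^{-T}X}\big\rVert_p\le Cm^4\norm{\skal{\Theta_{T+1},X'}}_p .
\]
\end{proposition}

Thus the increment of $Y^0$ can be replaced by an independent copy of $X$, at the price of running the other paths for one more unit of time. We first show that \eqref{eq:N} is stable under two operations. Call $u(y,\zeta)$ \emph{tame} if it is smooth in $\zeta$ and if $u$ and each of its $\zeta$-derivatives are bounded and Lipschitz in $y$, locally uniformly in $\zeta$.

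\begin{lemma}\label{lem:semigroup}
Let $u$ be tame and $a>0$. Suppose that, for each fixed $\zeta$, $u$ satisfies $\N(k,a)$ in the sense of distributions in $y$. Then $u$ is convex in $\zeta$, and for $r>0$ the function $P_ru$ is smooth, tame and satisfies $\N(k,ae^{-r})$.
\end{lemma}

\begin{proof}
Smoothness is parabolic regularity, and tameness follows from Lemma \ref{lem:BE}\,(1). Fix $\zeta$. Taking $\Xi=0$ shows that $Lu+ku$ is a nonnegative measure. Let $\lambda$ be the density of the absolutely continuous part of $Lu$. The terms $\B$ and $\Q$ are locally bounded functions. Using a countable dense set of matrices, we find that for almost every $y$
\begin{equation}\label{eq:ae}
\lambda+2\B(u,\Xi)+a\Q(u,\Xi)\ge-ku\qquad\text{for all }\Xi .
\end{equation}
Scaling $\Xi$ shows that $\nabla^2_\zeta u\ge0$.

The density $q$ of $Y_r$ under $\E_y$, with respect to $\nu$, is smooth and belongs to the domain of $L$ in $L^2(\nu)$. Test the measure $Lu+ku$ against $\chi_jq$, where $\chi_j\uparrow1$ are cutoff functions with $\norm{\nabla\chi_j}_\infty\to0$. In the limit we get $P_r\lambda(y)\le-\int\skal{\nabla q,\nabla u}_{\M}\,d\nu=LP_ru(y)$.

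Given $\Xi\colon T_y\M\to\R^N$, apply \eqref{eq:ae} at the point $Y_r$ with the map $\Xi W_r^*$, and take expectations. By Lemma \ref{lem:BE}\,(1),
\[
\E_y\B(u,\Xi W_r^*)=\B(P_ru,\Xi),\qquad\E_y\Q(u,\Xi W_r^*)\le e^{-r}\Q(P_ru,\Xi),
\]
and the claim follows.
\end{proof}

\begin{lemma}\label{lem:hom}
Let $p\ge3$ and $a\ge2$, and let $u(y,\theta)\ge0$ be smooth and satisfy $\N(1,a)$. Then
\[
U(y,\theta,w):=w^p\big(p+u(y,\theta/w)\big)^{2p},\qquad w>0,
\]
satisfies $\N(2p,a)$ with respect to the parameter $\zeta=(\theta,w)$.
\end{lemma}

\begin{proof}
By homogeneity we may compute at $w=1$. Put $v=p+u$ and $b=2p$. Write $\Xi e_i=(\vartheta_i,\omega_i)$, and define $\tilde\Xi e_i:=\vartheta_i-\omega_i\theta$. At $s=0$, the curve $s\mapsto(\theta+s\vartheta_i)/(1+s\omega_i)$ has first derivative $\tilde\Xi e_i$ and second derivative $-2\omega_i\tilde\Xi e_i$. Put $\sigma_i:=\partial_{\tilde\Xi e_i}v/v$ and $\tau_i:=\sigma_i+\partial_{e_i}v/v$. By \eqref{eq:sos} and the chain rule,
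\begin{align*}
\frac{\G_\Xi U}U={}&b\,\frac{\G_{\tilde\Xi}v}v+ap(p-1)|\omega|^2+b(b-1)|\tau|^2+2pb\skal{\omega,\tau}\\
&+(a-1)b(b-1)|\sigma|^2+2b\big((a-1)p-a\big)\skal{\omega,\sigma}.
\end{align*}
The first term is at least $-b$. Minimizing over $\tau$ and $\sigma$, the sum of the other terms is at least $|\omega|^2$ times
\[
ap(p-1)-\frac b{b-1}\Big(ap^2-2ap+\frac{a^2}{a-1}\Big)\ge ap\Big(p-1-\frac{2(p^2-2p+2)}{2p-1}\Big)=\frac{ap(p-3)}{2p-1},
\]
which is nonnegative.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $a=500$.

\textbf{Step 1.} We define a test function. Let $\eta$ be a smooth even probability density on $\R^n$, supported in the compact set $\{\theta:\norm{\skal{\theta,X}}_p\le c_0p\}$. Let $\Psi*\eta$ denote the convolution in $\theta$. It is tame, it dominates $\Psi$ by convexity, and by Proposition \ref{prop:Psi} it satisfies $\N(1,a)$ in the sense of distributions in $y$ for each fixed $\theta$. By Lemma \ref{lem:semigroup}, the function $u:=P_T(\Psi*\eta)$ is smooth and satisfies $\N(1,a)$. Let $U$ be as in Lemma \ref{lem:hom}, and put $U_r:=P_rU$. Then $U$ is tame, and $U_r$ is convex in $\zeta$ and satisfies $\N(2p,ae^{-r})$.

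Fix $\delta>0$, and consider the closed convex set
\[
\mathcal C:=\{(\theta,w):w\ge\delta,\ \norm{\skal{\theta,X}}_p\le c_0pw\}.
\]
On $\mathcal C$ the ratio $\theta/w$ is bounded. By homogeneity, the $\zeta$-derivatives of $U_r$ of order at most two, and their Lipschitz constants in $y$, are bounded there by $C_*w^p$, uniformly in $y$ and $r$. For $\zeta=(\theta,w)\in\mathcal C$, Lemma \ref{lem:size} and Jensen's inequality give
\begin{equation}\label{eq:Umean}
\int U(y,\zeta)\,d\nu(y)\le(7p)^{2p}w^p .
\end{equation}
Lemma \ref{lem:local} and \eqref{eq:expmom}, applied to $\theta/w$, give
\begin{equation}\label{eq:Ulocal}
\E_y\big|\skal{\theta,x(Y_T)-e^{-T}x(y)}\big|^p\le w^p\big(p+u(y,\theta/w)\big)^p\le p^{-p}\,U(y,\zeta).
\end{equation}

Define $\kappa\colon\M^m\to\mathcal C$ by $\kappa:=\big(\Theta,\ \delta+(c_0p)^{-1}\norm{\skal{\Theta,X'}}_{L^p(X')}\big)$. For $t\le T+1$ let $\kappa_t:=P_{T+1-t}^{\otimes m}\kappa$ and
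\[
\zeta_t=(\Theta_t,w_t):=\kappa_t(Y_t^1,\dots,Y_t^m).
\]
This is a continuous martingale with values in $\mathcal C$ and with all moments. We study
\[
G(r,t):=\E\,U_r(Y_0,\zeta_t)>0,\qquad r>0,\ T<t<T+1 .
\]

\textbf{Step 2.} We compute the partial derivatives of $G$. Below, $U_r$ and its derivatives are evaluated at $(Y_0,\zeta_t)$. Let $d_j\kappa_t$ be the differential of $\kappa_t$ in its $j$-th variable, at $(Y^1_t,\dots,Y^m_t)$. It\^o's formula gives
\begin{equation}\label{eq:dt}
\partial_tG=\sum_{j=1}^m\E\,\Q(U_r,d_j\kappa_t)\ge0 .
\end{equation}

Let $W^j_t$ be the damped parallel transport along $Y^j$, and put $\Xi:=\sum_{j=1}^md_j\kappa_t\circ W_t^j$. Since $\nabla^2_\zeta U_r\ge0$ and each $W_t^j$ is a contraction,
\begin{equation}\label{eq:Q}
\E\,\Q(U_r,\Xi)\le m\,\partial_tG .
\end{equation}
Consider the vector field $\mathcal V(y):=\E_y[\nabla_yU_r(y,\zeta_t)]$ on $\M$. It depends on $y$ through the first argument of $U_r$ and through the starting points of the $m$ paths. By Lemma \ref{lem:BE}\,(1), its divergence with respect to $\nu$ is
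\[
\operatorname{div}_\nu\mathcal V(y)=\E_y\,LU_r+\E_y\,\B(U_r,\Xi).
\]
Both $|\mathcal V|$ and the last term are $\nu$-integrable, and $LU_r+2pU_r\ge0$. Integrating against the cutoffs $\chi_j$ and using monotone convergence, we obtain $\E\,LU_r=-\E\,\B(U_r,\Xi)$. Since $\partial_rU_r=LU_r$, Tonelli's theorem now gives
\begin{equation}\label{eq:dr}
\partial_rG=\E\,LU_r=-\E\,\B(U_r,\Xi).
\end{equation}
The right-hand sides of \eqref{eq:dt} and \eqref{eq:dr} are continuous in $(r,t)$ by dominated convergence, so $G$ is of class $C^1$.

\textbf{Step 3.} We let $r$ and $t$ increase together. Apply $\N(2p,ae^{-r})$ to $U_r$ with the map $-\lambda\Xi$, where $\lambda>0$, and take expectations. By \eqref{eq:Q} and \eqref{eq:dr},
\[
(1+2\lambda)\,\partial_rG+am\lambda^2e^{-r}\,\partial_tG\ge-2p\,G .
\]
Choose $\lambda=e^{r/2}/(am)$ and $t(r):=T+1-e^{-r/2}$. Then $am\lambda^2e^{-r}=\lambda e^{-r/2}\le(1+2\lambda)t'(r)$. Since $\partial_tG\ge0$, we obtain
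\[
\frac d{dr}\log G(r,t(r))\ge-\frac{2p}{1+2e^{r/2}/(am)} .
\]
The integral of the right-hand side over $(0,\infty)$ equals $-4p\log(1+250m)$.

As $r\to0$, $G(r,t(r))$ tends to $\E\,U(Y_0,\zeta_T)$. As $r\to\infty$, the Lipschitz constant of $U_r(\cdot,\zeta)$ is at most $C_*e^{-r/2}w^p$, so $G(r,t(r))$ tends to $\E\int U(y,\zeta_{T+1})\,d\nu(y)$. In both limits, domination is provided by Doob's inequality. With \eqref{eq:Umean} we arrive at
\[
\E\,U(Y_0,\zeta_T)\le(1+250m)^{4p}(7p)^{2p}\,\E\,w_{T+1}^p .
\]
Given $Y_0$, the path $Y^0$ is independent of $\zeta_T$. Hence \eqref{eq:Ulocal} yields
\[
\big\lVert\skal{\Theta_T,x(Y^0_T)-e^{-T}X}\big\rVert_p\le49\,(1+250m)^4\,p\,\norm{w_{T+1}}_p .
\]
Finally, $p\norm{w_{T+1}}_p\le p\delta+c_0^{-1}\norm{\skal{\Theta_{T+1},X'}}_p$. Let $\delta\to0$.
\end{proof}

\section{The polynomial case: Proofs of Theorems \ref{thm:main} and \ref{thm:two}}\label{sec:poly}

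For a polynomial $g$ of degree at most $m$, its \emph{polar form} is
\[
\widehat g(z_1,\dots,z_m):=\sum_{d=0}^m\frac1{d!}\binom md^{-1}\sum_{I\subset[m],\,|I|=d}\Big\langle g^{(d)}(0),\bigotimes_{i\in I}z_i\Big\rangle .
\]
It is symmetric, affine in each variable, and satisfies $\widehat g(x,\dots,x)=g(x)$. Moreover,
\begin{equation}\label{eq:polar}
\nabla_{z_m}\widehat g(z_1,\dots,z_m)=\tfrac1m\,\widehat{\nabla g}(z_1,\dots,z_{m-1}),
\end{equation}
where $\widehat{\nabla g}$ is the polar form of $\nabla g$ in $m-1$ variables.

In the setting of Section \ref{sec:linear}, let $Z_t^j:=e^tx(Y_t^j)$. Given $Y_0$, these are independent martingales started at $X$. Hence
\[
\Delta_t(g):=\widehat g(Z^1_t,\dots,Z^m_t)
\]
is a martingale with $\Delta_0(g)=g(X)$. We write $\mathcal D_p(g):=\sum_{d=1}^m\norm{S_d(g)}_p$. The following statement is stronger than \eqref{eq:main} and is better suited to induction.

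\begin{proposition}\label{prop:ind}
For $m\ge1$ and $T\ge0$ there is a constant $C_{m,T}$, depending only on $m$ and $T$, with the following property. For every regular $X$, every polynomial $g$ of degree at most $m$ and every $p\ge3$,
\[
\norm{\Delta_T(g)-\E g(X)}_p\le C_{m,T}\,\mathcal D_p(g).
\]
\end{proposition}

\begin{proof}
For $m=1$, the left-hand side equals $e^T\norm{S_1(g)}_p$ by stationarity. Let $m\ge2$, and assume the claim for $m-1$ and all $T$. The left-hand side is nondecreasing in $T$, so we may suppose that $T\ge3m$.

\textbf{Step 1.} We bound $b:=\norm{\Delta_T(g)-g(X)}_p$. Replace the arguments $X$ in $\widehat g(X,\dots,X)$ by $Z^1_T,\dots,Z_T^m$, one at a time. By \eqref{eq:polar}, the $j$-th difference is the conditional expectation of
\[
\tfrac1m\big\langle\widehat{\nabla g}\big((Z^i_T)_{i\ne j}\big),\,Z_T^j-X\big\rangle
\]
given the paths $Y^1,\dots,Y^j$. Here $Z_T^j-X=e^T(x(Y_T^j)-e^{-T}X)$, and $\widehat{\nabla g}((Z^i_t)_{i\ne j})$ is a martingale. Apply Jensen's inequality, and then Proposition \ref{prop:key} with $Y^j$ in the role of $Y^0$. This gives
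\[
b\le Cm^4e^T\big\lVert\skal{\widehat{\nabla g}(Z^1_{T+1},\dots,Z^{m-1}_{T+1}),X'}\big\rVert_p .
\]
Given $X'=x'$, the variable inside the norm is $\Delta_{T+1}(g_{x'})$, where $g_{x'}:=\skal{\nabla g,x'}$ has degree at most $m-1$. By the induction hypothesis, its conditional $L^p$ norm is at most
\[
|\skal{\E g^{(1)}(X),x'}|+C_{m-1,T+1}\sum_{d=1}^{m-1}\big\lVert\skal{\E g^{(d+1)}(X),x'\otimes X^{(1)}\otimes\dots\otimes X^{(d)}}\big\rVert_p .
\]
Taking the $L^p$ norm in $x'$, we obtain $b\le C'_{m,T}\,\mathcal D_p(g)$.

\textbf{Step 2.} We show that $\norm{g(X)-\E g(X)}_p\le16b$, which completes the proof. Put $\tilde g(y):=g(x(y))$ and
\[
\mathcal N(y):=\big(\E_y|\Delta_T(g)-\tilde g(y)|^p\big)^{1/p},
\]
so that $\norm{\mathcal N}_{L^p(\nu)}=b$. We have $\tilde g(y')=\E_{y'}\Delta_T(g)$. Apply the first Harnack inequality of Lemma \ref{lem:BE}\,(2) on $\M^m$, at the points $(y',\dots,y')$ and $(y,\dots,y)$. Since $p\ge3$ and $T\ge3m$, it gives
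\[
|\tilde g(y')-\tilde g(y)|^p\le\mathcal N(y)^p\,e^{\rho(y,y')^2/8}.
\]
Let $\mu$ be a median of $g(X)$. The set $E:=\{\tilde g\le\mu,\ \mathcal N\le4b\}$ has $\nu(E)\ge\frac14$. Optimizing over $y\in E$ and using Lemma \ref{lem:BE}\,(4), we get
\[
\E(g(X)-\mu)_+^p\le(4b)^p\int e^{\rho(y',E)^2/8}\,d\nu(y')\le4(4b)^p .
\]
The same bound holds for the negative part. Thus $\norm{g(X)-\mu}_p\le8b$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $p\ge3$, inequality \eqref{eq:main} is the case $T=0$ of Proposition \ref{prop:ind}, combined with the approximation in Section \ref{sec:moment}. Applying \eqref{eq:Borell} and Minkowski's inequality to one vector $X^{(j)}$ at a time gives
\begin{equation}\label{eq:reg}
\norm{S_d(f)}_q\le(Cq/p)^d\norm{S_d(f)}_p,\qquad q\ge p\ge1 .
\end{equation}
This extends \eqref{eq:main} to $1\le p<3$.

The passage from moments to tails is standard; cf.\ \cite{PMS94}. Put $S:=\max_d|S_d(f)|$ and $Z:=|f(X)-\E f(X)|$. We may assume that $S$ is not almost surely zero. By \eqref{eq:reg} and the Paley--Zygmund inequality, there is $K\ge1$ such that $\PP(S\ge\frac12\norm S_p)\ge e^{-Kp}$ for all $p\ge1$. By \eqref{eq:main} and \eqref{eq:reg}, there is $K'$ such that $\norm Z_{Kp}\le K'\norm S_p$ for all $p\ge1$. Both constants depend only on $D$.

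If $2t\le\norm S_1$, then $\PP(S\ge t)\ge e^{-K}$, and \eqref{eq:tail} is trivial. If $2t=\norm S_p$ for some $p\ge1$, then
\[
\PP(Z>2eK't)\le e^{-Kp}\le\PP(S\ge t).
\]
In the remaining case $\norm S_p<2t$ for all $p$, and therefore $Z\le2K't$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Sums of independent log-concave vectors are log-concave, so only the lower bound needs proof. Write $X=\xi_1+\dots+\xi_D$ with independent copies $\xi_j$. We argue by induction on the degree $k\le D$ of $f$, the case $k=0$ being trivial.

Let $\E_j$ denote integration over $\xi_j$. The operator $\prod_{j\le k}(\mathrm{Id}-\E_j)$ annihilates every term in the expansion of $f(X)$ which does not involve all of $\xi_1,\dots,\xi_k$. It therefore maps $f(X)-\E f(X)$ to $\skal{f^{(k)},\xi_1\otimes\dots\otimes\xi_k}$. Since $S_k(f)$ is a sum of $D^k$ variables with this distribution,
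\[
\norm{S_k(f)}_p\le(2D)^k\norm{f(X)-\E f(X)}_p .
\]
Let $g$ be the polynomial of degree $k$ with $g^{(k)}=f^{(k)}$ and $\E g^{(d)}(X)=0$ for $0\le d<k$. It is constructed by choosing its homogeneous parts from the top down. By Theorem \ref{thm:main}, $\norm{g(X)}_p\le C_D\norm{S_k(f)}_p$. The polynomial $f-g$ has degree less than $k$, and $S_d(f-g)=S_d(f)$ for $d<k$. The induction hypothesis, applied to $f-g$, finishes the proof.
\end{proof}

\appendix
\section{Two matrix estimates}\label{sec:app}

\begin{lemma}\label{lem:matrix}
Let $K_\pm$ be positive definite $n\times n$ matrices, $K=K_++K_-$, and $R=\sum_\pm\tr(K_\pm-I-\log K_\pm)$. Then
\[
\norm{K^{-1/2}(K_+-K_-)}_{\HS}^2\le2R,
\]
and $K$ has at most $3R$ eigenvalues smaller than $1$.
\end{lemma}

\begin{proof}
Write $K_\pm=\frac12K^{1/2}(I\pm B)K^{1/2}$, where $B$ is symmetric and $\norm B_{\mathrm{op}}<1$. The squared norm in question equals $\tr(KB^2)$, and
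\[
R=2\big[\tr(K/2)-n-\log\det(K/2)\big]-\log\det(I-B^2).
\]
The last term is nonnegative. Each eigenvalue of $K$ smaller than $1$ contributes at least $2(\log2-\frac12)>\frac13$ to the first term, which proves the second claim. The inequality $\tr S-n\ge\log\det S$ holds for every matrix $S$ with positive eigenvalues. Applying it to $S=\frac12K(I-B^2/2)$ gives
\[
R-\tfrac12\tr(KB^2)\ge2\log\det(I-B^2/2)-\log\det(I-B^2)\ge0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:trim}
Let $\Gamma$ be the final value of the solution of $\dot\Gamma_s=\Gamma_sA_s$, $\Gamma_0=I$, where $A_s$ is symmetric and piecewise continuous. Let $\Lambda=\int\norm{A_s}_{\HS}\,ds$. Then there is a subspace of codimension at most $\Lambda^2/16$ on which $\Gamma-I$ has Hilbert--Schmidt norm at most $15\Lambda$.
\end{lemma}

\begin{proof}
Let $\Gamma_s=O_sS_s$ be the polar decomposition, with $O_s$ orthogonal and $S_s$ positive definite. The matrix $\Omega=O^T\dot O$ is antisymmetric, and $\Omega S+\dot S=SA$. In an eigenbasis of $S$, with eigenvalues $t_i$, this gives
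\[
\Omega_{ij}=\frac{t_i-t_j}{t_i+t_j}A_{ij},\qquad\dot S_{ii}=t_iA_{ii}.
\]
Hence $\norm{\dot O}_{\HS}\le\norm A_{\HS}$, and
\[
\frac d{ds}\norm{\log S}_{\HS}^2=2\sum_iA_{ii}\log t_i\le2\norm{\log S}_{\HS}\norm A_{\HS}.
\]
At the final time we therefore have $\norm{O-I}_{\HS}\le\Lambda$ and $\norm{\log S}_{\HS}\le\Lambda$.

Take the span of the eigenvectors of $S$ with $t_i\le e^4$. Its codimension is at most $\Lambda^2/16$. For these eigenvalues $|t_i-1|\le14|\log t_i|$, and the claim follows from $\Gamma-I=O(S-I)+(O-I)$.
\end{proof}

\end{document}
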